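\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Poi}{\mathrm{Poisson}}

\title{Activated random walk is explosive in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60K35, 82C22}

\begin{document}

\begin{abstract}
We study activated random walk on $\Z^d$ from a translation-ergodic
configuration whose particles may be asleep. We show that at any supercritical
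density, one active particle keeps the system active forever with positive
probability, and a positive density of active particles does so almost surely.
This proves a conjecture of Rolla that was previously known only for $d=1$.
\end{abstract}

\maketitle

\section{Introduction}

Activated random walk (ARW) is one of the standard mathematical models of
self-organized criticality \cite{DRS,Rolla,LS24}. Each particle on $\Z^d$ is
either active or asleep. Active particles follow independent simple random walks
at rate $1$. An active particle without company falls asleep at rate
$\lambda\in(0,\infty)$, and it then stays put until another particle lands on it.
The \emph{odometer} $m(x)$ is the total number of jumps made from $x$. We say that
the system \emph{fixates} if $m$ is finite everywhere and \emph{explodes} if $m$
is infinite everywhere.

Rolla, Sidoravicius, and Zindy \cite{RSZ} proved that there is a critical density
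$\rho_c=\rho_c(d,\lambda)$ with the following property. A translation-ergodic
configuration of \emph{active} particles with mean $\rho$ a.s.\ fixates if
$\rho<\rho_c$ and a.s.\ explodes if $\rho>\rho_c$. It is known that
$0<\rho_c\le1$ (see \cite{Rolla}). The assumption of activity cannot simply be
dropped, since a configuration of sleeping particles does nothing at any density.
Rolla conjectured that this is the only obstruction: above $\rho_c$, a single
active particle should be able to set off an endless avalanche (see
\cite{Rolla,FHJMRR}). The question is basic to self-organized criticality, where
each new particle is added to a system that is entirely asleep. If dense sleeping
states could withstand such additions, the model would have a second threshold
above $\rho_c$.

On the line, the conjecture is now a theorem. Brown, Hoffman, and Son \cite{BHS}
proved it for i.i.d.\ configurations, and Forien, Hoffman, Johnson, Meisel,
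Richey, and Rolla \cite{FHJMRR} proved it for ergodic ones. These results followed
the proof of the one-dimensional density conjecture \cite{HJJ,Forien}, whose
methods depend on the order of $\Z$. We know of no earlier result for $d\ge2$ that
applies at all densities above $\rho_c$.

In this paper we prove the conjecture in every dimension. A \emph{configuration}
is a map $\sigma\colon\Z^d\to\{0,\mathfrak s,1,2,\dots\}$, where $\mathfrak s$
denotes one sleeping particle, and $|\sigma(x)|$ is the number of particles at
$x$.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $\lambda\in(0,\infty)$, and let $\sigma$ be translation-ergodic
with $\E|\sigma(0)|>\rho_c$. For almost every $\sigma$, every configuration that
agrees with $\sigma$ off a finite set and contains an active particle explodes
with positive probability.
\end{theorem}

Thus the theorem of \cite{RSZ} extends to every ergodic initial law that is not
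already absorbed:

\begin{corollary}\label{cor:threshold}
Let $\sigma$ be translation-ergodic, with an active particle at the origin with
positive probability. Then $\sigma$ a.s.\ fixates if $\E|\sigma(0)|<\rho_c$ and
a.s.\ explodes if $\E|\sigma(0)|>\rho_c$.
\end{corollary}

Both results come from a quantitative statement about deterministic
configurations. Call $\sigma$ \emph{supercritical} if there are an integer $K$ and
a number $\rho>\rho_c$ such that every half-open cube $I\subset\R^d$ with rational
corners satisfies
\begin{equation}\label{eq:super}
 \liminf_{R\to\infty}R^{-d}\sum_{x\in RI\cap\Z^d}\min(|\sigma(x)|,K)
 \ge\rho\operatorname{vol}(I).
\end{equation}
No rate of convergence is assumed. In particular, $\sigma$ may have empty moats of
width $o(R)$ at distance $R$ from the origin.

\begin{theorem}\label{thm:quant}
Let $\sigma$ be supercritical. There is an $r_0$, depending only on $d$,
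$\lambda$, and $|\sigma|$, such that if $r\ge r_0$ and $\sigma$ has no sleeping
particle within distance $r$ of the origin, then $\sigma$ explodes with
probability at least $1-\exp(-r^{1/60})$.
\end{theorem}

Our starting point is an idea that Johnson and Richey \cite{JR} used to bound the
subcritical odometer on $\Z$. They construct a stable odometer that leaves behind
\emph{more} than the initial density. It does so by growing quadratically and
drawing particles inward \cite[Remark~3.4]{JR}. The growth makes the failure
probabilities summable, and the least-action principle then bounds the true
odometer. They also show that a supercritical interval of length $n$ forces an
odometer of order $n^2$ \cite[Proposition~3.5]{JR}. Both arguments use the layer
percolation of \cite{HJJ}, which is specific to $d=1$. We build such funnels in
any dimension from stopped random walks. We then use them in the contrapositive:
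above $\rho_c$ they cannot exist at all scales, and this forces a supercritical
ball to push particles a macroscopic distance outward.

Our results concern the odometer and say nothing about time. We expect the
following, which we cannot prove.

\begin{conjecture}
Start from i.i.d.\ sleeping particles of supercritical density and add one active
particle. On the event of explosion, the set of sites visited by time $t$ contains
a ball of radius $ct$ for all large $t$.
\end{conjecture}

\subsection{Notation}
Let $Q_R=\{x\in\Z^d:|x|_\infty\le R\}$ and $B_R=\{x\in\Z^d:|x|\le R\}$. Let $X$ be
rate-one simple random walk, with generator
$\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$, semigroup $P_t$, and kernel
$p_t$. The coordinates of $X$ are independent, with symmetric unimodal laws.
Hence, for $t\ge1$ and unit vectors $e$,
\begin{equation}\label{eq:heat}
 p_t(x)\le Ct^{-d/2},\qquad \sum_x|p_t(x+e)-p_t(x)|\le Ct^{-1/2}.
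\end{equation}
Constants $c,C$ without subscripts depend only on $d$. For finite $V$, let $G_V$
be the Green operator of the walk killed on leaving $V$. Thus $\Delta G_Vh=-h$ on
$V$ and $G_Vh=0$ off $V$. Since $\Delta|x|^2=1$,
\begin{equation}\label{eq:exit}
 R^2-|x|^2\le G_{B_R}1(x)\le(R+1)^2\qquad(x\in B_R).
\end{equation}
A $\Poi(\mu)$ configuration has independent Poisson numbers of active particles
with means $\mu(x)$. We write $\|\cdot\|$ for the $\ell^2$ norm.

\section{Setup}

We use the sitewise representation \cite[Section~2]{Rolla}, in which each site
carries an i.i.d.\ stack of jump and sleep instructions. We record the stack at
$x$ as follows. The \emph{arrow} $a_x(k)$, $k\ge1$, is the target of the $k$th
jump instruction. The \emph{mark} $b_x(k)$, $k\ge0$, equals $1$ if a sleep
instruction lies between the $k$th and $(k+1)$st jump instructions, and $0$
otherwise. All these variables are independent. Arrows are uniform neighbors, and
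marks are Bernoulli with mean $\lambda/(1+\lambda)$.

A site that has made $k$ jumps will make another exactly when it holds more than
$b_x(k)$ particles. We then call it \emph{unstable}, and \emph{toppling} it sends
one particle along its next arrow. An initially sleeping particle at $x$ is
represented by one particle at $x$, with $b_x(0)$ replaced by $1$.

An \emph{odometer} is any function $u\colon\Z^d\to\Z_{\ge0}$. Its net inflow at
$x$ is
\[
 \Phi u(x)=\#\{(y,k):1\le k\le u(y),\ a_y(k)=x\}-u(x).
\]
We say that $u$ is \emph{stable at $x$} for $\sigma$ if
\begin{equation}\label{eq:stable}
 |\sigma(x)|+\Phi u(x)\le b_x(u(x)).
\end{equation}
For fixed $u(x)$, the left side is increasing in the values of $u$ at the
neighbors of $x$.

Let $V$ be finite, and topple unstable sites of $V$ in any order. Suppose $u$ is
stable on $V$. The running odometer never exceeds $u$, because while it is at most
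$u$, any site of $V$ at which it equals $u$ is stable. This is the
\emph{least-action principle}. If all marks are set to zero, the procedure walks
every particle out of $V$. It therefore ends a.s., at an odometer $e_{V,\sigma}$
that is stable on $V$ for any marks. So for the true marks it also ends, at an
odometer $m_{V,\sigma}$ that does not depend on the order and lies below every
odometer stable on $V$. It increases when we enlarge $V$, add particles, or wake
particles. The odometer of ARW is $m=\sup_Vm_{V,\sigma}$; see
\cite[Theorem~2.7]{Rolla} for the correspondence with the continuous-time process.

For an odometer $w$, the \emph{stacks above $w$} consist of the arrows
$a_x(w(x)+k)$ and marks $b_x(w(x)+k)$. A superscript $w$ means that a quantity is
computed from these stacks.

\begin{lemma}\label{lem:shift}
Let $\sigma$ and $\zeta$ have only active particles, and let $w$ be an odometer.
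\begin{enumerate}[(a)]
\item If $\sigma+\Phi w\le\zeta$ on $V$, then $w+m^w_{V,\zeta}$ is stable on $V$
for $\sigma$.
\item If $\sigma+\Phi w\ge\zeta$ on $V$, and $u$ is stable on $V$ for $\sigma$
with $u\ge w$ on $V$ and its neighbors, then $m^w_{V,\zeta}\le u-w$ on $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from $\Phi(w+v)=\Phi w+\Phi^wv$. The same identity shows in (b)
that $(u-w)\one_V$ is stable on $V$ for $\zeta$ and the stacks above $w$. Now
apply the least-action principle.
\end{proof}

Our odometers $w$ will be produced by \emph{walkers}. Start with a deterministic
or Poisson configuration on $V$. Move its particles one after another along the
arrows, ignoring the marks. At each visit to $x\in V$, a particle stops for good
with a given probability $q(x)$, using an independent coin. It is removed if it
leaves $V$. Each step reads an arrow that has not been seen before. So the paths
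are independent stopped random walks, and the stacks above the resulting odometer
have their original law and are independent of the starting points and paths.

\begin{lemma}\label{lem:noise}
Let $V$ lie in a translate of $Q_R$, and let $w$ be produced by walkers in $V$,
with $\E w\le R^{2.1}$ everywhere. If $R$ is large depending on $d$, then
\[
 \P\bigl(\max|w-\E w|>R^{1.6}\bigr)\le\exp(-R^{1/20}).
\]
\end{lemma}
\begin{proof}
Let $Z$ be the number of jumps that one walker makes from $y$. Given $Z\ge1$, it
is geometric with mean at most $G_V(y,y)$. By looking at the first coordinate of
the walk, $G_V(y,y)\le\Gamma:=CR$. Hence $\E Z^j\le j!\,\Gamma^{j-1}\E Z$. For
either type of starting configuration and $|\theta|\le1/(2\Gamma)$, summing
$\E[e^{\theta Z}-1-\theta Z]$ over walkers gives
\[
 \log\E e^{\theta(w(y)-\E w(y))}\le2\theta^2\Gamma\,\E w(y).
\]
Take $\theta=\pm R^{-1/2}/(4\Gamma)$. The probability of a deviation of $R^{1.6}$
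at $y$ is then at most $2\exp(-cR^{0.1})$, and we sum over $y$.
\end{proof}

The next lemma lets us prescribe the shape of $w$. The stopping rule in its proof
is the local rule of Lov\'asz and Winkler \cite{LW}.

\begin{lemma}\label{lem:floor}
Let $V$ and $R$ be as in Lemma~\ref{lem:noise}. Let $0\le g\le R^{2.1}$ vanish off
$V$, and let $\mu,\nu\ge0$ satisfy $\mu+\Delta g\le\nu$ on $V$. Let $\sigma$ be
$\Poi(\mu)$. Using extra randomness, we can construct an odometer $w$ supported on
$V$ and a $\Poi(\nu)$ configuration $\zeta$ on $V$ such that
\begin{enumerate}[(i)]
\item $\sigma+\Phi w\le\zeta$ on $V$, with equality if $\mu+\Delta g=\nu$ on $V$;
\item the stacks above $w$ have their original law and are independent of $\zeta$;
\item $\max|w-g|\le R^{1.6}$ with probability at least $1-\exp(-R^{1/20})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Add independent $\Poi(\nu-\Delta g-\mu)$ particles to $\sigma$. Run all particles
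as walkers with $q=\nu/(\nu+g)$, taking $q=1$ where $\nu+g=0$. Let $\zeta$ be the
configuration of stopped walkers. Then (i) and (ii) hold, and $\zeta$ is Poisson.
The expected number $n(x)$ of visits to $x$ is the unique solution on $V$ of
\[
 n(x)=\nu(x)-\Delta g(x)+\frac1{2d}\sum_{y\sim x,\ y\in V}(1-q(y))\,n(y).
\]
The function $n=\nu+g$ solves this equation. So $\E\zeta=qn=\nu$ and
$\E w=(1-q)n=g$, and Lemma~\ref{lem:noise} gives (iii).
\end{proof}

\section{Proofs}

The proof has three steps. In Section~\ref{sec:funnel} we show that a Poisson
configuration of density above $\rho_c$ in a box of radius $\ell$ has an odometer
of order $\ell^2$ with probability bounded away from zero. Otherwise we could glue
funnels together into a finite stable odometer on $\Z^d$. Gluing by minima appears
in the work of Dirr, Dondl, and Scheutzow on pinned interfaces \cite{DDS}, and our
induction on scales is in the spirit of Sidoravicius and Teixeira \cite{ST}.

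In Section~\ref{sec:inner} we turn this into a lower bound on the odometer of a
ball that holds with high probability. If the ball retained too many particles,
its odometer would stay close to one of a small number of deterministic profiles.
Many independent boxes would then each violate the first step. A union bound over
all profiles is used for interfaces in \cite{DS}. Here we make the number of
profiles small enough by an energy pigeonhole over scales, as in proofs of the
regularity lemma.

In Section~\ref{sec:growth} we deduce that an awake ball wakes a larger ball, and
we iterate.

\subsection{Funnels}\label{sec:funnel}

For a $\Poi(\rho)$ configuration $\sigma$, define
\[
 \pi(\rho,\ell,\delta)=\P\bigl(\max m_{Q_\ell,\sigma}>\delta\ell^2\bigr).
\]
This is increasing in $\rho$ and decreasing in $\delta$.

\begin{proposition}\label{prop:criterion}
For each $\rho_1\in(\rho_c,2]$ there are $\delta,p\in(0,1)$ such that
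$\pi(\rho_1,\ell,\delta)>p$ for all large integers $\ell$.
\end{proposition}

The \emph{core} of a box $Q=z+Q_\ell$ is $z+Q_{\ell/2}$, and its \emph{rim} is
$\{x:|x-z|_\infty=\ell\}$. A \emph{$\delta$-funnel on $Q$ over a function
$\varphi$} is an odometer $u$, supported on $Q$ and stable on $Q$, such that
\[
 u\le\varphi+2\delta\ell^2\ \text{ on the core},\qquad
 u\ge\varphi+9\delta\ell^2\ \text{ on the rim}.
\]
Whether one exists depends only on the configuration and stacks in $Q$.

We glue funnels $u_i$ on boxes $Q^i$ by setting $u(x)=\min\{u_i(x):x\in Q^i\}$,
with $u=0$ off the boxes. Suppose that the minimum at $x$ is attained by $u_i$ and
that $x$ is not on the rim of $Q^i$. Then $u\le u_i$ at all neighbors of $x$, so
$u$ is stable at $x$.

\begin{lemma}\label{lem:funnel}
Let $\ell$ be large depending on $d$, and let $\delta\ge\ell^{-0.4}$ and
$40\delta\le\rho\le2$. Let $\sigma$ be $\Poi(\rho-40\delta)$. Let $Q=z+Q_\ell$,
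and suppose that $0\le\varphi\le\ell^{2.1}/2$ on $Q$ and its neighbors. The
probability that there is no $\delta$-funnel on $Q$ over $\varphi$ is at most
\begin{enumerate}[(a)]
\item $\pi(\rho,\ell,\delta)+\exp(-\ell^{1/20})$ if $\Delta\varphi\le0$ on $Q$;
\item $\exp(-\ell^{1/20})$ if $\Delta\varphi\le-2$ on $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f(x)=\sum_{i=1}^d\bigl((|x_i-z_i|-\ell/2)_+\bigr)^2$. Then $\Delta f\le1$,
$f=0$ on the core, and $f\ge\ell^2/4$ on the rim. Put
$g=(\varphi+40\delta f)\one_Q$. Then $0\le g\le\ell^{2.1}$, and
$\Delta g\le\Delta\varphi+40\delta$ on $Q$. Apply Lemma~\ref{lem:floor} on $Q$,
with $\nu=\rho$ in case (a) and $\nu=0$ in case (b). By
Lemma~\ref{lem:shift}(a), $u=w+m^w_{Q,\zeta}$ is stable on $Q$. Outside an event
of the stated probability, $|w-g|\le\ell^{1.6}\le\delta\ell^2$ and
$m^w_{Q,\zeta}\le\delta\ell^2$. Then $u$ is a funnel.
\end{proof}

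Set $A=49d$.

\begin{lemma}\label{lem:step}
Let $\ell,\delta,\rho$ be as in Lemma~\ref{lem:funnel}. If $M\le\ell^{1/20}$ is an
integer that is large depending on $d$, then
\[
 \pi(\rho-40\delta,M\ell,A/M)\le
 M^{5d}\bigl(\pi(\rho,\ell,\delta)^2+\exp(-\ell^{1/20})\bigr).
\]
\end{lemma}
\begin{proof}
Let $L=M\ell$, $\pi=\pi(\rho,\ell,\delta)$, and $\varepsilon=\exp(-\ell^{1/20})$.
Consider the $N=(2M+1)^d$ boxes $z+Q_\ell$ with $z\in\ell\Z^d\cap Q_L$. Their
cores cover $Q_L$.

Let $\psi$ be the convex $C^1$ function that equals $2dt^2$ for $|t|\le4\ell$ and
is affine on either side of this interval. For each center $z$, put
\[
 \varphi_z(x)=48d\ell L-\psi(x_1-z_1).
\]
On all the boxes and their neighbors, $0\le\varphi_z\le48d\ell L\le\ell^{2.1}/2$.
Also $\Delta\varphi_z\le0$ everywhere, and $\Delta\varphi_z=-2$ on each box that
meets $z+Q_\ell$.

Call a box \emph{bad} if, for some center $z$, it has no $\delta$-funnel over
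$\varphi_z$. By Lemma~\ref{lem:funnel}(a), a box is bad with probability at most
$N(\pi+\varepsilon)$, and disjoint boxes are bad independently. Together with
Lemma~\ref{lem:funnel}(b), this shows that the following two statements hold
outside an event of probability
$N^4(\pi+\varepsilon)^2+N^2\varepsilon\le M^{5d}(\pi^2+\varepsilon)$:
\begin{itemize}
\item no two disjoint boxes are bad;
\item for every $z$, each box meeting $z+Q_\ell$ has a funnel over $\varphi_z$.
\end{itemize}
Let $z$ be the center of a bad box, or any center if there is none. Then all $N$
boxes have funnels over $\varphi_z$, and we glue them. Each $x\in Q_L$ lies in a
core, so the minimum at $x$ is at most $\varphi_z(x)+2\delta\ell^2$ and is not
attained on a rim. The glued odometer is therefore stable on $Q_L$. By least
action, $m_{Q_L,\sigma}\le48d\ell L+2\delta\ell^2\le AL^2/M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
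Let $M\ge2^{60}$ be a power of two that is large depending on $d$ and satisfies
$200A/M<\rho_1-\rho_c$. Put $M_k=2^kM$ and $\delta_k=2A/M_k$. We take
$\delta=\delta_0$ and $p=M^{-16d}$. Suppose for a contradiction that
$\pi(\rho_1,L_0,\delta)\le p$ for some $L_0\ge M^{60}$.

Define $L_{k+1}=M_kL_k$, so that $L_k\ge M_k^{60}$ for all $k$. Define
$r_0=\rho_1$ and $r_{k+1}=r_k-40\delta_k$, which decrease to
$r_\infty=\rho_1-160A/M$. We claim that $\pi(r_k,L_k,\delta_k)\le M_k^{-16d}$.
Assume this for $k$, and let $M'$ be an integer in $[M_k,M_kM_{k+1}]$. Since
$M'\le M_k^3\le L_k^{1/20}$, Lemma~\ref{lem:step} gives
\begin{equation}\label{eq:between}
 \pi(r_{k+1},M'L_k,A/M')\le M_k^{15d}\bigl(M_k^{-32d}+e^{-M_k^3}\bigr)
 \le M_{k+1}^{-16d}.
\end{equation}
The case $M'=M_k$ is the claim for $k+1$.

Now let $\ell_j=2^jL_1$ for $j\ge0$. There are $\log_2M_{k+1}$ values of $j$ with
$\ell_j\in[L_{k+1},L_{k+2})$. For each of them, \eqref{eq:between} gives
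$\pi(r_\infty,\ell_j,A/M)\le M_{k+1}^{-16d}$. As $M$ is large,
\[
 \sum_{j\ge0}\bigl(\pi(r_\infty,\ell_j,A/M)+\exp(-\ell_j^{1/20})\bigr)<1.
\]
Take a Poisson configuration on $\Z^d$ of density $r_\infty-40A/M>\rho_c$. By
Lemma~\ref{lem:funnel}(a), with positive probability every $Q_{\ell_j}$ has an
$(A/M)$-funnel $u_j$ over $0$. The rim of $Q_{\ell_j}$ lies in the core of
$Q_{\ell_{j+1}}$, and there
\[
 u_{j+1}\le8(A/M)\ell_j^2<9(A/M)\ell_j^2\le u_j.
\]
So gluing the $u_j$ gives a finite odometer that is stable on all of $\Z^d$. By
least action, the system fixates with positive probability. This contradicts the
definition of $\rho_c$.
\end{proof}

\subsection{Lower bound on the odometer in a ball}\label{sec:inner}

In this section $D=B_R$ and $G=G_D$.

\begin{proposition}\label{prop:inner}
Fix $\rho_2>\rho_c$, $\beta>0$, and $K$. If $R$ is large, then every configuration
$\tau\le K$ of active particles on $D$ satisfies
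\[
 \P\bigl(m_{D,\tau}\ge G(\tau-\rho_2)-2\beta R^2\text{ on }D\bigr)
 \ge1-\exp(-R^{1/50}).
\]
\end{proposition}

Fix $\rho_1\in(\rho_c,\min(\rho_2,2))$, and take $\delta$ and $p$ from
Proposition~\ref{prop:criterion}. Call $\xi\in\{0,1\}^D$ \emph{crowded} if
\[
 G\xi(y)>\rho_2\,G1(y)+\beta R^2\quad\text{for some }y\in D.
\]
Let $T_t$ be the semigroup of the walk killed on leaving $D$. Then
\begin{equation}\label{eq:smooth}
 Gh-GT_th=\int_0^tT_rh\,dr.
\end{equation}
Put $\gamma=1/(40d)$. Given a scale $\ell$, put $s=\delta\ell^2/8$ and partition
$\Z^d$ into \emph{tiles}, the translates of $Q_{\ell+1}$ by $(2\ell+3)\Z^d$. A
tile is \emph{deep} if it lies in $B_{R-R^{1-\gamma/2}}$.

The following deterministic lemma says that crowded configurations have few
essentially different potentials.

\begin{lemma}\label{lem:net}
There are $c_1,C_1>0$ such that, for large $R$, the crowded configurations can be
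covered by at most $C_1$ classes. Each class $\mathcal C$ has an integer scale
$\ell\in[R^{1-\gamma},C_1R^{1-\gamma}]$ and a subset
$\mathcal N\subseteq\mathcal C$ with the following properties, where
$n=\lceil c_1(R/\ell)^d\rceil$.
\begin{enumerate}[(a)]
\item For each $\xi'\in\mathcal N$ there are $n$ deep tiles on which
$T_s\xi'\ge\rho_1$.
\item For each $\xi\in\mathcal C$ there is a $\xi'\in\mathcal N$ such that
$|G(\xi-\xi')|\le2s$ on all but at most $pn/4$ tiles.
\item $|\mathcal N|\le\exp(p^2n/2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J$ be a large integer. We will choose $c_1$ first, then $J$, and then $R$.

\emph{The classes.} For $1\le j\le J^8$, let
$\ell_j=\lceil R^{1-\gamma}\rceil J^{2j}$. At scale $\ell=\ell_j$, call an
eigenvalue $\omega$ of $-\Delta$ on $D$ with zero boundary values \emph{low} if
$\omega\le J^{-2}\ell^{-2}$, \emph{high} if $\omega>J^2\ell^{-2}$, and
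\emph{middle} otherwise. Write
$h=h_{\rm low}+h_{\rm mid}+h_{\rm high}$ for the corresponding orthogonal
decomposition. The middle ranges for different $j$ are disjoint, and
$\|\xi\|^2\le|D|$. So each $\xi\in\{0,1\}^D$ satisfies
\begin{equation}\label{eq:band}
 \|\xi_{\rm mid}\|\le J^{-4}|D|^{1/2}
\end{equation}
for some $j$. The $j$th class $\mathcal C$ consists of the crowded $\xi$ for which
\eqref{eq:band} holds at scale $\ell_j$. We now fix $j$.

\emph{A sampling bound.} For $1\le r\le\ell^2$ and any $h$ on $D$,
\begin{equation}\label{eq:sample}
 \sum_{\text{tiles }S}\ \max_S|T_rh|^2\le Cr^{-d/2}\|h\|^2.
\end{equation}
Indeed, $|T_rh(x)|^2\le\sum_yp_r(x-y)h(y)^2$, so it is enough to show that
$\sum_S\max_{x\in S}p_r(x-y)\le Cr^{-d/2}$. This sum is a product of $d$
one-dimensional sums. In each, all but three of the maxima are bounded by the
average over the adjacent interval nearer to $y$. So each factor is at most
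$Cr^{-1/2}+1/\ell\le Cr^{-1/2}$.

\emph{Proof of (a).} Let $\xi\in\mathcal C$ and $t=J\ell^2=o(R^2)$. Let
$W=\{T_t\xi>\rho_2\}$. Since $\xi$ is crowded and $T_t\xi\le1$,
\eqref{eq:smooth} gives $G\one_W(y)\ge\beta R^2/2$ for some $y$. On the other
hand, split the lifetime of the walk at the times $\theta R^2$ and $R^2/\theta$.
Use \eqref{eq:heat} on the middle part, and use \eqref{eq:exit} with Markov's
inequality on the last part. This gives
\[
 G\one_W\le5\theta R^2+C\theta^{-1-d/2}|W|R^{2-d}.
\]
Taking $\theta=\min(\beta,1)/20$ shows that $|W|\ge c_0R^d$, with $c_0$ depending
only on $d$ and $\beta$. Only $o((R/\ell)^d)$ tiles meet $D$ without being deep.
Hence $W$ meets at least $2n$ deep tiles, for a choice of $c_1$ that depends only
on $d$ and $\beta$.

From a deep tile, the walk leaves $D$ by time $t$ with probability at most
$Ct/R^{2-\gamma}=o(1)$. So $T_t\xi=P_t\xi+o(1)$ there. By \eqref{eq:heat},
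$P_t\xi$ varies by at most $CJ^{-1/2}$ on a tile. Thus, if $J$ is large,
$T_t\xi\ge(\rho_1+\rho_2)/2$ on each of the $2n$ tiles.

Next write $T_s\xi-T_t\xi=T_{s/2}h$, where $h=(T_{s/2}-T_{t-s/2})\xi$. The
multiplier $e^{-s\omega/2}-e^{-(t-s/2)\omega}$ lies in $[0,1]$. It is at most
$t\omega\le1/J$ for low $\omega$, and at most $e^{-\delta J^2/16}\le1/J$ for high
$\omega$. By \eqref{eq:band}, $\|h\|^2\le2J^{-2}|D|$. By \eqref{eq:sample}, the
number of tiles on which $|T_s\xi-T_t\xi|$ exceeds $(\rho_2-\rho_1)/2$ somewhere
is at most
\[
 C(\rho_2-\rho_1)^{-2}\delta^{-d/2}J^{-2}(R/\ell)^d.
\]
This is at most $n$ for large $J$, which proves (a) for every $\xi\in\mathcal C$.

\emph{Proof of (b).} Let $\varrho=J^{-2}\ell^2|D|^{1/2}$. Choose a maximal set
$\mathcal N\subseteq\mathcal C$ for which the vectors $G\xi'_{\rm low}$ are
pairwise more than $\varrho$ apart. Given $\xi\in\mathcal C$, choose
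$\xi'\in\mathcal N$ with $\|G(\xi-\xi')_{\rm low}\|\le\varrho$, and let
$h=G(\xi-\xi')$. The middle part of $h$ has norm at most $2\varrho$ by
\eqref{eq:band}, and the high part has norm at most $\varrho$. So
$\|h\|\le4\varrho$. By \eqref{eq:sample}, $|T_sh|$ exceeds $s$ somewhere on at
most
\[
 Cs^{-2-d/2}\varrho^2\le C\delta^{-2-d/2}J^{-4}(R/\ell)^d
\]
tiles, which is at most $pn/4$ for large $J$. Finally, $|h-T_sh|\le s$ by
\eqref{eq:smooth}.

\emph{Proof of (c).} Let $\omega_1\le\omega_2\le\cdots$ be the eigenvalues.
Comparison with the box $Q_R\supseteq D$ gives $\omega_i\ge ci^{2/d}R^{-2}$. So
there are at most $I=\lceil C(R/(J\ell))^d\rceil$ low eigenvalues. The vectors
$G\xi'_{\rm low}$ lie in an ellipsoid with semi-axes
$|D|^{1/2}/\omega_i\ge\varrho$. The balls of radius $\varrho/2$ around them are
disjoint and lie in the same ellipsoid dilated by $3/2$. Comparing volumes,
\[
 \log|\mathcal N|\le\sum_{\omega_i\text{ low}}\log\frac{3J^2}{\omega_i\ell^2}
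 \le\sum_{i\le I}\log\bigl(CJ^4(I/i)^{2/d}\bigr)
 \le C\,\frac{\log J}{J^d}\,(R/\ell)^d.
\]
This is at most $p^2n/2$ for large $J$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inner}]
Let $\Lambda=R^{1/20}$, and let $\sigma$ be $\Poi(\Lambda)$ on $D$. Put
$u=m_{D,\sigma}$, and let $\xi\in\{0,1\}^D$ be the final configuration. Following
Lawler, Bramson, and Griffeath \cite{LBG}, we continue the remaining particles
until they leave $D$. This gives
\begin{equation}\label{eq:ghost}
 e_{D,\sigma}=u+e^u_{D,\xi}.
\end{equation}
Given the history of the stabilization, the unused arrows are i.i.d. So
Lemma~\ref{lem:noise} applies to $e_{D,\sigma}$ and, conditionally, to
$e^u_{D,\xi}$. Outside an event of probability $2\exp(-R^{1/20})$,
\begin{equation}\label{eq:ushape}
 |e^u_{D,\xi}-G\xi|\le R^{1.6}\quad\text{and}\quad
 |u-G(\Lambda-\xi)|\le2R^{1.6}.
\end{equation}

We first show that $\xi$ is unlikely to be crowded. Fix a class from
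Lemma~\ref{lem:net}, an element $\xi'\in\mathcal N$, and $n$ tiles as in part (a).
Let
\[
 g=\bigl(G(\Lambda-T_s\xi')-4s\bigr)_+,\qquad \nu=\Lambda+\Delta g.
\]
Where $g>0$ we have $\Delta g\ge T_s\xi'-\Lambda$, and where $g=0$ we have
$\Delta g\ge0$. Hence $\nu\ge T_s\xi'\ge0$ on $D$. Apply Lemma~\ref{lem:floor} to
the same $\sigma$ and the same stacks. It gives an odometer $w$ for which
$\zeta=\sigma+\Phi w$ is $\Poi(\nu)$ on $D$.

Call one of the $n$ tiles \emph{quiet} if $\max m^w_{Q,\zeta}\le\delta\ell^2$,
where $Q$ is the translate of $Q_\ell$ with the same center. These $n$ events are
independent. Each has probability at most $1-p$ by
Proposition~\ref{prop:criterion}, since $\nu\ge\rho_1$ on the tile. By Hoeffding's
inequality,
\begin{equation}\label{eq:quiet}
 \P\bigl(\text{at least $(1-p/4)n$ of the tiles are quiet}\bigr)\le e^{-p^2n}.
\end{equation}

Now suppose that $\xi$ is matched with $\xi'$ in Lemma~\ref{lem:net}(b), that
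\eqref{eq:ushape} holds, and that $|w-g|\le R^{1.6}$. Consider one of the $n$
tiles on which $|G(\xi-\xi')|\le2s$. The tile is deep, so \eqref{eq:exit} gives
$G(\Lambda-T_s\xi')\ge R^{2-\gamma/2}>4s$ on it. Thus
$g=G(\Lambda-T_s\xi')-4s$ there. Also $|G(\xi'-T_s\xi')|\le s$ by
\eqref{eq:smooth}. Therefore, on this tile,
\[
 |u-w-4s|\le3s+3R^{1.6}\le4s,
\]
that is, $0\le u-w\le\delta\ell^2$. By Lemma~\ref{lem:shift}(b), the tile is
quiet. So the event in \eqref{eq:quiet} occurs.

We sum over $\xi'$ and over the classes. Each class contributes at most
$e^{p^2n/2}\bigl(e^{-p^2n}+\exp(-R^{1/20})\bigr)$, and $n$ is of order
$R^{\gamma d}=R^{1/40}$. Hence, for some $c_2>0$ and all large $R$,
\begin{equation}\label{eq:crowded}
 \P(\xi\text{ is crowded})\le\exp(-c_2R^{1/40}).
\end{equation}

It remains to pass from $\sigma$ to $\tau$. We do this by walking out the surplus
particles, as in \cite{LL,Forien}. The event $\{\sigma\ge\tau\}$ has probability
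at least $1/2$ for large $R$. On this event, run the particles of $\sigma-\tau$ as
walkers until they leave $D$, and let $v$ be their odometer. Then
$u\le v+m^v_{D,\tau}$ by Lemma~\ref{lem:shift}(a) and least action. Also
$e_{D,\sigma}=v+e^v_{D,\tau}$. With \eqref{eq:ghost}, this gives
\[
 m^v_{D,\tau}\ge u-v=e^v_{D,\tau}-e^u_{D,\xi}.
\]
Apply Lemma~\ref{lem:noise} to $e^v_{D,\tau}$, and use \eqref{eq:ushape} and
\eqref{eq:crowded}. Outside an event of probability
$\exp(-c_2R^{1/40})+3\exp(-R^{1/20})$, the right side is at least
\[
 G(\tau-\xi)-2R^{1.6}\ge G(\tau-\rho_2)-2\beta R^2.
\]
Given $\sigma\ge\tau$, the odometer $m^v_{D,\tau}$ has the law of $m_{D,\tau}$.
This completes the proof.
\end{proof}

\subsection{Growth of the avalanche}\label{sec:growth}

Let $\sigma$ satisfy \eqref{eq:super} with constants $K$ and $\rho$. Put
$h=\min(|\sigma|,K)$ and
\[
 \rho_2=\frac{\rho+\rho_c}2,\qquad \kappa=\rho-\rho_2,\qquad
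 \alpha=\frac{\kappa}{200dK},\qquad \tau_R=h\one_{B_{(1-2\alpha)R}}.
\]
Since $\rho\le K$, we have $\alpha\le1/200$. We regard the particles of $\tau_R$
as active.

\begin{lemma}\label{lem:potential}
For large $R$, we have $G_{B_R}(\tau_R-\rho_2)\ge\kappa\alpha R^2/2$ on
$B_{(1-\alpha)R}$.
\end{lemma}
\begin{proof}
Write $G=G_{B_R}$. We first show that, uniformly on $B_R$,
\begin{equation}\label{eq:mean}
 Gh\ge\rho\,G1-o(R^2).
\end{equation}
Fix a small rational $\theta>0$, and let $t=\theta R^2$. If $H$ is the exit time
from $B_R$, then
\[
 Gh(y)=\E_y\int_0^Hh(X_r)\,dr,\qquad GP_th(y)=\E_y\int_t^{H+t}h(X_r)\,dr.
\]
So $|Gh-GP_th|\le Kt$. Let $\bar h$ be obtained by averaging $h$ over the cubes of
a grid of side $\theta R$. The gradient bound in \eqref{eq:heat} gives
$|P_th-P_t\bar h|\le CK\sqrt\theta$. By \eqref{eq:super}, $\bar h\ge\rho-o(1)$ on
$B_{2R}$. Also $\P_0(|X_t|>R)\le\theta$. Hence
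$P_th\ge\rho-CK\sqrt\theta-o(1)$ on $B_R$. Since $\theta$ is arbitrary,
\eqref{eq:mean} follows from \eqref{eq:exit}.

Next we bound the time spent in the shell $S=B_R\setminus B_{(1-2\alpha)R}$. Let
\[
 \Psi(x)=\bigl((|x|^2-(1-3\alpha)^2R^2)_+\bigr)^2.
\]
This is a convex increasing function of $|x|^2$, so $\Delta\Psi\ge0$ everywhere.
On $S$,
\[
 \Delta\Psi(x)\ge\frac1{2d}\sum_{y\sim x}(|y|^2-|x|^2)^2\ge\frac{4|x|^2}{d}
 \ge\frac{R^2}{d}.
\]
Also $0\le\Psi\le(7\alpha R^2)^2$ on $B_{R+1}$. By optional stopping,
$G\one_S\le49d\alpha^2R^2$.

On $B_{(1-\alpha)R}$ we have $G1\ge\alpha R^2$ by \eqref{eq:exit}. Therefore
\[
 G(\tau_R-\rho_2)\ge\kappa\,G1-K\,G\one_S-o(R^2)
 \ge\bigl(\kappa\alpha-49dK\alpha^2-o(1)\bigr)R^2\ge\kappa\alpha R^2/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Define radii by $(1-2\alpha)R_0=r$ and $(1-2\alpha)R_{k+1}=(1-\alpha)R_k$. Let
$A_k=B_{(1-2\alpha)R_k}$. Let $m_k=m_{B_{R_k},\tau_{R_k}}$, computed with the
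original marks, and let
\[
 E_k=\{m_k\ge\kappa\alpha R_k^2/4\text{ on }A_{k+1}\}.
\]
By Lemma~\ref{lem:potential} and Proposition~\ref{prop:inner} with
$\beta=\kappa\alpha/8$, we have $\P(E_k^c)\le\exp(-R_k^{1/50})$ once $r$ is large.
The radii grow geometrically. So for large $r$, all the $E_k$ occur with
probability at least $1-\exp(-r^{1/60})$.

Let $m$ be the odometer of $\sigma$ for the same stacks. We claim that
\begin{equation}\label{eq:wake}
 \text{if $m\ge1$ at every sleeping site of $\sigma$ in $A_k$, then $m\ge m_k$.}
\end{equation}
This is a form of the preemptive abelian property of Levine and Silvestri
\cite{LS21}. Choose a finite $V\supseteq B_{R_k}$ such that $u=m_{V,\sigma}$ is at
least $1$ at those sites. By least action, it is enough to check that $u$ is
stable on $B_{R_k}$ for $\tau_{R_k}$ and the original marks. Since
$\tau_{R_k}\le|\sigma|$, this is clear except at a sleeping site $x$ with
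$u(x)=0$. Such a site lies outside $A_k$, so $\tau_{R_k}(x)=0$. Stability for
$\sigma$ reads $1+\Phi u(x)\le1$, and so \eqref{eq:stable} holds for $\tau_{R_k}$
as well. This proves \eqref{eq:wake}.

The hypothesis of \eqref{eq:wake} holds for $k=0$, because $A_0=B_r$ has no
sleeping site. If it holds for $k$ and $E_k$ occurs, then it holds for $k+1$. So
on $\bigcap_kE_k$ we have $m\ge\kappa\alpha R_k^2/4$ on $A_{k+1}$ for every $k$,
and $m$ is infinite everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $K$ such that $\rho:=\E\min(|\sigma(0)|,K)>\rho_c$. The multiparameter
ergodic theorem \cite[Chapter~6]{Krengel} gives the a.s.\ limit of the averages in
\eqref{eq:super} over each rectangle with a corner at the origin. By
inclusion--exclusion, $\sigma$ is a.s.\ supercritical. So is every $\sigma'$ that
agrees with it off a finite set.

Suppose that $\sigma'$ has an active particle at $x_0$. Take $r\ge r_0$ from
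Theorem~\ref{thm:quant} for the counts $|\sigma'|$. Fix a closed nearest-neighbor
path from $x_0$ that visits every site of $B_r$, and let $w(x)$ be the number of
times it leaves $x$. With positive probability, the first $w(x)$ arrows at each
$x$ follow the path and the original marks $b_x(0),\dots,b_x(w(x)-1)$ are zero.

On this event we can move one particle around the path by toppling only unstable
sites. Indeed, the current mark is always zero, except at the first visit to a
sleeping site, which then holds two particles. Afterward the particle counts are
again $|\sigma'|$, no particle in $B_r$ is asleep, and the stacks above $w$ have
their original law. By Theorem~\ref{thm:quant}, the system now explodes with
positive conditional probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
If $\E|\sigma(0)|<\rho_c$, then waking all particles only increases $m$, and the
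resulting configuration fixates by \cite{RSZ}. If $\E|\sigma(0)|>\rho_c$, then
$\sigma$ a.s.\ contains an active particle, so it explodes with positive
probability by Theorem~\ref{thm:main}. Explosion is a translation-invariant event.
The joint law of $\sigma$ and the independent i.i.d.\ stacks is ergodic, so this
event has probability one.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} fails at every density below $\rho_c$. To see this, wake
all particles and add an independent $\Poi(\varepsilon)$ configuration, with
$\varepsilon$ small enough that the sum a.s.\ fixates. The added configuration
dominates any given finite one with positive probability. So every finite
modification of $\sigma$ a.s.\ fixates, and the threshold for explosion is exactly
$\rho_c$. Our argument says nothing at $\rho_c$ itself, since both the funnels and
the growth step consume a fixed amount of excess density. We have not tried to
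optimize the exponent $1/60$.
\end{remark}

\end{document}
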